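\documentclass[a4paper]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}

\numberwithin{equation}{section}
{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\newtheorem{notation}[definition]{Notation}
\newtheorem{remark}[definition]{Remark}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}

\newcommand{\cG}{\mathbb{G}}
\newcommand{\cK}{\mathbb{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ot}{\otimes}
\newcommand{\otvn}{\overline{\otimes}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\tr}{\operatorname{tr}}
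\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\LARGE\bf Unclassifiably many hyperfinite Temperley--Lieb--Jones subfactors
and applications to minimal actions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent In \cite{DV}, De Rijdt and Vander Vennet used cotensor products to
move actions between monoidally equivalent quantum groups. We apply this idea
to the uniqueness problem for hyperfinite subfactors with trivial standard
invariant. For every integer $n\geq 5$, we construct continuum many pairwise
non-isomorphic hyperfinite subfactors of index $n$ with Temperley--Lieb--Jones
standard invariant, and we prove that such subfactors cannot be classified by
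countable structures. As an application, we obtain the same conclusion for the
minimal actions of $\SO_q(3)$ on a Powers factor, where $q+q^{-1}=\sqrt n$.
\end{abstract}

\section*{Introduction}

Since Jones introduced the index \cite{Jo}, subfactors of the hyperfinite
II$_1$ factor have mainly been studied through their standard invariant. Popa
proved that this invariant is complete when it satisfies an amenability
condition \cite{Po2}, as it does in index at most $4$. Above index $4$, the
smallest possible standard invariant is already non-amenable. This is the
Temperley--Lieb--Jones invariant, for which the higher relative commutants
contain nothing beyond the algebra generated by the Jones projections. Popa
realized it at every index with non-hyperfinite factors \cite{Po1}. Hyperfinite
examples come from commuting squares, see for instance \cite{Bi2,BC}.

This raises a basic question: \emph{is a hyperfinite subfactor with
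Temperley--Lieb--Jones standard invariant determined by its index?} We refer to
\cite{BNP,BV,Po3} for discussions of the classification problem beyond the
amenable case. To our knowledge, no index was known at which there are even two
non-isomorphic subfactors of this kind.

For some other standard invariants, non-uniqueness is well understood. Bisch,
Nicoara and Popa \cite{BNP} found continuous families of irreducible
hyperfinite subfactors of index $6$ with a common standard invariant. Brothier
and Vaes \cite{BV} showed that the hyperfinite subfactors of index $6$ with
standard invariant $A_3*D_4$ are not classifiable by countable structures.
These results are the closest predecessors of ours. They concern subfactors
$R^H\subset R\rtimes K$ and depend on the rigidity of Bernoulli type actions of
the group generated by $H$ and $K$. A Temperley--Lieb--Jones subfactor has no
intermediate subfactor, and there is no such group to work with.

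In this article, we answer the question negatively at every integer index
$n\geq5$. There are continuum many isomorphism classes, and they admit no
classification by countable structures (Theorem \ref{thm.main}). In particular,
this phenomenon already occurs at index $5$. Our subfactors $N\subset M$ also
have no non-trivial central sequences for $M$ that lie in $N$. Bisch \cite{Bi1}
obtained hyperfinite examples of this behavior with a different standard
invariant.

The starting point is the principle of \cite{DV}: a problem on actions may be
solved for whichever monoidally equivalent quantum group is most convenient,
and the solution is carried over by a cotensor product. In \cite{DV}, the
convenient quantum group is the coamenable one. We go in the other direction.
The even part of the Temperley--Lieb--Jones category of index $n$ is the
representation category of the coamenable quantum group $\SO_q(3)$, and also
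that of the quantum permutation group $S_n^+$. Only the function algebra of the
latter has a rich supply of finite dimensional representations. Among them are
the congruence representations of $\PSL_2(\Z)$, which have a uniform spectral
gap by Selberg's theorem.

From a sequence of such representations we build an action of $S_n^+$, and its
cotensor product with $\C^n$ is our subfactor. Constructions of this type go
back to Banica \cite{Ba2,Ba3} and Vaes \cite{Va}, and the standard invariant is
computed with the generation theorems of \cite{Ba4,BCF}. The new ingredient is
a rigidity theorem. If the dimensions in the sequence grow fast enough, an
isomorphism that almost preserves $n$ given projections must almost preserve
\emph{every} stage of the inductive limit, with a uniform error. The spectral
gap estimate behind it uses a multiplicity argument in the spirit of Sarnak and
Xue \cite{SX}, and is related to the separated quantum expanders of Pisier
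\cite{Pi}. We conclude with a separability argument, of the kind used by Connes
\cite{Co3} and Ozawa \cite{Oz}, and with Hjorth's turbulence theorem \cite{Hj}.

Finally, we transport our actions back to $\SO_q(3)$. Masuda and Tomatsu
\cite{MT} proved that a coamenable compact quantum group of Kac type has only
one minimal action on the hyperfinite II$_1$ factor. We show that the analogous
statement fails outside the Kac case: for $q+q^{-1}=\sqrt n$, the minimal
actions of $\SO_q(3)$ on the Powers factor of type III$_{q^2}$ cannot be
classified by countable structures (Theorem \ref{thm.minimal}).

Our method needs the index to be an integer. We do not settle the uniqueness
question at other indices.

\section{Notations}

Throughout, $n\geq5$ is a fixed integer. We write $\cL(H)$ for the bounded
operators on a Hilbert space $H$ and, when $H$ is finite dimensional, $\tr$ for
the normalized trace. The symbol $\|\cdot\|_{\HS}$ denotes the non-normalized
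Hilbert--Schmidt norm of an operator between Hilbert spaces.

Let $(Q,\tau)$ be a tracial von Neumann algebra. We put
$\|x\|_2=\tau(x^*x)^{1/2}$ and $L^2_0(Q)=L^2(Q)\ominus\C1$. Left and right
multiplication by $x$ on $L^2(Q)$ are denoted by $L(x)$ and $R(x)$. The trace
preserving conditional expectation onto a subalgebra $Q_0$ is $E_{Q_0}$, and we
use the same symbol for the projection onto $L^2(Q_0)$. If $Q$ is a matrix
algebra, $\dim Q$ is its dimension as a vector space. Every linear map $S$ from
$L^2(Q)$ to a Hilbert space then satisfies
\begin{equation}\label{eq.haar}
\|S\|_{\HS}^2=(\dim Q)\int_{\mathcal U(Q)}\|Sx\|^2\,dx\;,
\end{equation}
where $dx$ is the Haar probability measure on the unitary group.

Two subfactors $N\subset M$ and $\tilde N\subset\tilde M$ are
\emph{isomorphic} if some isomorphism $M\to\tilde M$ maps $N$ onto $\tilde N$.

\section{Preliminaries}

\subsection*{The quantum permutation group}

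\begin{definition}
A \emph{magic unitary} on a Hilbert space $H$ is an $n\times n$ matrix
$u=(u_{ij})$ of projections in $\cL(H)$ in which every row and every column has
sum $1$.
\end{definition}

The transpose $u^t$ of a magic unitary is magic. So is the matrix product $uv$
of two magic unitaries, provided that all entries of $u$ commute with all
entries of $v$.

We denote by $\cG=S_n^+$ Wang's quantum permutation group \cite{Wa}. Its Hopf
$^*$-algebra $\cC(\cG)$ is generated by the entries of a universal magic
unitary $U$, with $\Delta(U_{ij})=\sum_kU_{ik}\ot U_{kj}$. Thus magic unitaries
on $H$ are the same as $^*$-representations of $\cC(\cG)$ on $H$. The Haar
state $h$ is a trace. A family of quantum subgroups \emph{topologically
generates} $\cG$ if no proper quantum subgroup contains all of them.
Equivalently, for every $l$, a vector in $(\C^n)^{\ot l}$ that is fixed by all
members of the family is fixed by $\cG$.

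\begin{theorem}[\cite{Ba4,BCF}]\label{thm.gen}
There is no quantum group strictly between $S_5$ and $S_5^+$. For $k\geq6$, the
subgroups $S_k$ and $S_{k-1}^+$ topologically generate $S_k^+$.
\end{theorem}

Let $e_1,\dots,e_n$ be the minimal projections of $\C^n$. The formula
$\delta(e_j)=\sum_ie_i\ot U_{ij}$ defines a right action of $\cG$, which is
ergodic and preserves the uniform trace. Let
$A_0=\C\subset A_1=\C^n\subset A_2=M_n(\C)\subset\cdots$ be the Jones tower,
with its Markov trace.

\begin{theorem}[\cite{Ba1,Ba3}]\label{thm.tower}
The action $\delta$ extends to compatible trace preserving actions on all
$A_l$. The fixed point algebra $A_l^{\cG}$ is generated by the Jones
projections of the tower that lie in $A_l$.
\end{theorem}

\subsection*{Cotensor products and monoidal equivalence}

Given a right action $\delta$ of $\cG$ on a von Neumann algebra $A$ and a left
action $\alpha$ on a von Neumann algebra $P$, we put
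\[
A\boxtimes P=\{x\in A\otvn P\mid(\delta\ot\id)(x)=(\id\ot\alpha)(x)\}\;.
\]
Note that $A\boxtimes L^\infty(\cG)=\delta(A)$.

A monoidal equivalence between $\cG$ and a compact quantum group $\cG'$ has a
von Neumann algebraic \emph{link algebra} $B$ \cite{BDRV}. It carries a left
action of $\cG'$ and a right action of $\cG$. These commute, are ergodic and
have a common invariant state $\omega$. We need the left-handed version of the
main result of \cite{DV}.

\begin{theorem}[Section 7 of \cite{DV}]\label{thm.dv}
The assignment $P\mapsto B\boxtimes P$ induces a bijection between the
conjugacy classes of actions of $\cG$ and those of $\cG'$. The fixed point
algebra of $B\boxtimes P$ is $1\ot P^{\cG}$. Corresponding spectral subspaces
of $P$ and $B\boxtimes P$ are isomorphic as $P^{\cG}$-bimodules.
\end{theorem}

We call an action \emph{minimal} if all its spectral subspaces are non-zero and
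the relative commutant of the fixed point algebra is trivial.

\subsection*{The modular group}

Write $\Gamma=\PSL_2(\Z)=\langle a\rangle*\langle b\rangle$, where
$a^2=b^3=1$, and let $\tau_\Gamma$ be the canonical trace on $\C[\Gamma]$. We
use the following classical facts, due to Selberg and Frobenius. See
\cite{Se,Lu}.

\begin{theorem}\label{thm.selberg}
There is a constant $\kappa>0$ with the following property. Let $p\geq5$ be a
prime and let $\sigma$ be a unitary representation of $\Gamma$ that factors
through $\PSL_2(\F_p)$. If $\xi$ is orthogonal to the invariant vectors, then
\[
\|\sigma(a)\xi-\xi\|^2+\|\sigma(b)\xi-\xi\|^2\geq\kappa^2\|\xi\|^2\;.
\]
Moreover, every non-trivial irreducible representation of $\PSL_2(\F_p)$ has
dimension at least $(p-1)/2$.
\end{theorem}

Let $\rho_p$ be the representation of $\Gamma$ on the functions with sum zero
on the projective line over $\F_p$. It is irreducible and has dimension $p$. A
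non-trivial element of $\PSL_2(\F_p)$ fixes at most two points of the line.
Hence
\begin{equation}\label{eq.trace}
\lim_{p\to\infty}\tr\rho_p(x)=\tau_\Gamma(x)\quad\text{for all }x\in\ell^1(\Gamma)\;.
\end{equation}

\subsection*{Classification by countable structures}

An equivalence relation on a Polish space is \emph{classifiable by countable
structures} if there is a Borel assignment of countable structures, in a
countable language, under which two points are equivalent exactly when their
structures are isomorphic. The translation action of $\ell^1$ on $\R^\N$ is
turbulent. By Hjorth's theorem, a Borel assignment of countable structures that
is $\ell^1$-invariant up to isomorphism therefore sends a comeager set into a
single isomorphism class. This gives the following criterion.

\begin{theorem}[Chapter 3 of \cite{Hj}]\label{thm.hjorth}
Let $\sim$ be an equivalence relation on $\R^\N$ with meager classes, such that
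$t\sim t'$ whenever $t-t'\in\ell^1$. Then $\sim$ is not classifiable by
countable structures.
\end{theorem}

\section{The subfactor associated with a sequence of magic unitaries}

\subsection{Construction of the action and of the subfactor}

Fix a sequence $(u^m)_{m\geq1}$ of magic unitaries on finite dimensional
Hilbert spaces $H_m$ of dimension at least $2$. Let
$\pi_m:\cC(\cG)\to\cL(H_m)$ be the corresponding representations. Put $N_0=\C$
and
\[
N_m=\cL(H_m)\ot\cdots\ot\cL(H_1)\;,
\]
with the inclusions $x\mapsto1\ot x$. The tracial completion of $\bigcup_mN_m$
is the hyperfinite II$_1$ factor, which we denote by $N$.

Let $(A,\tau,\delta)$ be either $(L^\infty(\cG),h,\Delta)$ or one of the
algebras $A_l$ with its trace and action. Since $\tau$ is invariant, the maps
\[
((\id\ot\pi_m)\delta)\ot\id:A\ot N_{m-1}\to A\ot N_m
\]
are trace preserving. For $A=L^\infty(\cG)$, they are first defined on
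$\cC(\cG)\ot N_{m-1}$ and then extended normally.

\begin{notation}
We denote by $\cF(A)$ the tracial inductive limit of this system, and we refer
to its subalgebra $A\ot N_m$ as \emph{level $m$}. We put
\[
P=\cF(L^\infty(\cG))\quad\text{and}\quad M=\cF(\C^n)\;.
\]
Both contain $N=\cF(\C)$. Level $m$ of $P$ is denoted by $P_m$.
\end{notation}

The maps $\Delta\ot\id$ on the levels define a trace preserving left action of
$\cG$ on $P$, with fixed point algebra $N$.

\begin{lemma}\label{lem.cotensor}
The inclusion $N\subset M$ is isomorphic to $1\ot N\subset\C^n\boxtimes P$. In
particular, it only depends on the conjugacy class of the action on $P$.
\end{lemma}

\begin{proof}
The map $\delta\ot\id$ is a trace preserving isomorphism from $\C^n\ot N_m$
onto $\C^n\boxtimes P_m$. By coassociativity, these isomorphisms are compatible
with the connecting maps. The expectations $E_{P_m}$ are equivariant, because
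$L^2(P_m)$ is a subrepresentation of $L^2(P)$. So $\id\ot E_{P_m}$ maps
$\C^n\boxtimes P$ onto $\C^n\boxtimes P_m$. These maps converge to the
identity, and hence the union of the $\C^n\boxtimes P_m$ is weakly dense.
\end{proof}

\subsection{The standard invariant}

Put $\varphi_m=\tr\circ\pi_m$. For $k<m$, let
$\varphi_{k,m}=\varphi_m*\cdots*\varphi_{k+1}$ be the convolution product.

\begin{definition}
The sequence $(u^m)$ is \emph{mixing} if, for every $k$, the states
$\varphi_{k,m}$ converge to $h$ pointwise on $\cC(\cG)$ as $m\to\infty$.
\end{definition}

\begin{proposition}\label{prop.tlj}
Suppose that $(u^m)$ is mixing. Then the action on $P$ is minimal, and
$N\subset M$ is an irreducible hyperfinite subfactor of index $n$ with
Temperley--Lieb--Jones standard invariant.
\end{proposition}

\begin{proof}
We claim that $N'\cap\cF(A)=A^{\cG}$. An element $y\in A^{\cG}$ is represented
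by $y\ot1$ at every level, so it commutes with $N$.

Conversely, take $x\in N'\cap\cF(A)$. Its expectation onto level $m$ commutes
with $N_m$. It is therefore of the form $x_m\ot1$, with $x_m\in A$ and
$\|x_m\|\leq\|x\|$. Let $y$ be an element of the spectral subalgebra of $A$
with $(\id\ot h)\delta(y)=0$. Place $y\ot1$ at level $k$ and compute its inner
product with $x$, first at level $k$ and then at level $m>k$. This gives
\[
\tau(x_k^*y)=\tau\bigl(x_m^*\,(\id\ot\varphi_{k,m})\delta(y)\bigr)\;.
\]
Since $\delta(y)$ is a finite sum of elementary tensors, the right hand side
tends to $0$ as $m\to\infty$. Hence $x_k\in A^{\cG}$ for every $k$. The algebra
$A^{\cG}$ is finite dimensional, so $x\in A^{\cG}$ and the claim follows.

We get $N'\cap P=\C1$ and $N'\cap M=\C1$. The action on $P$ is minimal because
$P$ contains $L^\infty(\cG)$ equivariantly. The factor $M$ is hyperfinite by
construction.

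The trace preserving expectations $A_l\to A_{l-1}$ are equivariant, so they
induce the expectations $\cF(A_l)\to\cF(A_{l-1})$. The Jones projection
$e\in A_{l+1}$ for $A_{l-1}\subset A_l$ is fixed by $\cG$ and equals $e\ot1$ at
every level. Working level by level, we see that $e$ implements the expectation
$\cF(A_l)\to\cF(A_{l-1})$, that its expectation onto $\cF(A_l)$ is $1/n$, and
that $\cF(A_l)e\cF(A_l)$ spans a dense subspace of $\cF(A_{l+1})$. By the
abstract characterization of the basic construction \cite{PP}, we have
$[M:N]=n$ and $(\cF(A_l))_l$ is the Jones tower of $N\subset M$. By the claim
and Theorem \ref{thm.tower}, all the relative commutants $N'\cap\cF(A_l)$ are
generated by Jones projections.
\end{proof}

\subsection{Summable perturbations}

\begin{proposition}\label{prop.sum}
Let $(u^m)$ and $(\tilde u^m)$ be sequences on the same Hilbert spaces, with
$\sum_m\|u^m-\tilde u^m\|<\infty$. Then the associated actions on $P$ and
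$\tilde P$ are conjugate.
\end{proposition}

\begin{proof}
Denote by $U^{(m)}\in M_n(P)$ and $\tilde U^{(m)}\in M_n(\tilde P)$ the copies
of $U$ at level $m$. Then $U^{(m-1)}=U^{(m)}u^m$ and
$\tilde U^{(m-1)}=\tilde U^{(m)}\tilde u^m$. Let $\theta_m:P_m\to\tilde P_m$ be
the identity map of $L^\infty(\cG)\ot N_m$. It is equivariant, trace preserving
and equal to the identity on $N_m$. For $m>k$, we have
\[
\theta_{m}(U^{(k)})-\theta_{m-1}(U^{(k)})
=\tilde U^{(m)}(u^{m}-\tilde u^{m})\,u^{m-1}\cdots u^{k+1}\;,
\]
which has norm $\|u^m-\tilde u^m\|$. So $\theta_m$ converges pointwise in norm
on the $^*$-algebra generated by all $N_k$ and all entries of the $U^{(k)}$.
The limit is trace preserving. It therefore extends to a normal equivariant
embedding $\theta:P\to\tilde P$, which is the identity on $N$.

The same estimate gives $\|\theta(U^{(m)})-\tilde U^{(m)}\|\to0$. Hence
$\tilde U^{(k)}$ is the norm limit of the matrices
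$\theta(U^{(m)})\tilde u^m\cdots\tilde u^{k+1}$, and $\theta$ is surjective.
\end{proof}

\section{Expanding magic unitaries}

\subsection{General theory}

\begin{definition}
Let $\gamma>0$ and $d\geq1$. A magic unitary $A$ on a Hilbert space $\cH$ is
\emph{$(\gamma,d)$-expanding} if
\begin{equation}\label{eq.exp}
\sum_{i,j}\|A_{ij}X-XC_{ij}\|_{\HS}^2\geq\gamma^2\|X\|_{\HS}^2
\end{equation}
for every magic unitary $C$ on a Hilbert space $K$ of dimension at most $d$ and
every linear map $X:K\to\cH$.
\end{definition}

This property is preserved under direct sums, under transposition and under
conjugation by permutation matrices. If we view $X$ as a vector in
$\cH\ot\overline K$, the left hand side of \eqref{eq.exp} equals
\begin{equation}\label{eq.form}
2n\|X\|^2-2\Bigl\langle X,\sum_{i,j}(A_{ij}\ot\overline{C}_{ij})X\Bigr\rangle\;,
\end{equation}
where $\overline C$ is the conjugate magic unitary on $\overline K$.

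\begin{notation}
Let $u$ be a magic unitary on a finite dimensional Hilbert space $H$. We define
the magic unitary $\Ad(u)=L(u)^tR(u)$ on $L^2(\cL(H))$, that is,
\[
\Ad(u)_{jk}\,x=\sum_iu_{ij}\,x\,u_{ik}\;.
\]
Since $\Ad(u)_{jk}1=\delta_{jk}1$, it restricts to a magic unitary $\Ad_0(u)$
on $L^2_0(\cL(H))$. We also put
\[
T_u=\frac1n\sum_j\Ad(u)_{jj}\quad\text{and}\quad\mu(u)=\tr(T_u^2)\;.
\]
\end{notation}

The operator $T_u$ is a positive contraction. The normalized trace of
$L(x)R(y)$ is $\tr(x)\tr(y)$, so that
\begin{equation}\label{eq.mu}
\mu(u)=\frac1{n^2}\sum_{i,j,k,l}\tr(u_{ij}u_{kl})^2\;.
\end{equation}

\subsection{Examples: congruence representations and their deformations}

Let $a_i\in\C[\Gamma]$, $i\in\Z/2$, and $b_j\in\C[\Gamma]$, $j\in\Z/3$, be the
spectral projections determined by $a=\sum_i(-1)^ia_i$ and
$b=\sum_je^{2\pi\im j/3}b_j$. Consider the block diagonal magic unitary
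\[
v=(a_{i-i'})_{i,i'\in\Z/2}\oplus(b_{j-j'})_{j,j'\in\Z/3}\oplus1_{n-5}
\in M_n(\C[\Gamma])\;.
\]
For every permutation matrix $g\in S_n$, the map $U\mapsto gvg^{-1}$ is a
surjective morphism of Hopf $^*$-algebras $\cC(\cG)\to\C[\Gamma]$. It defines a
quantum subgroup $\cK_g$ of $\cG$, with Haar state $\tau_\Gamma$.

\begin{lemma}\label{lem.gen}
The subgroups $\cK_g$, $g\in S_n$, topologically generate $\cG$.
\end{lemma}

\begin{proof}
Let $\cK$ be a quantum subgroup containing all $\cK_g$. The character
$a\mapsto-1$, $b\mapsto1$ sends $v$ to a transposition. So $\cK$ contains all
transpositions, and hence $S_n$. The subgroup $\cK_1$ lies in $S_5^+$ but not
in $S_5$, since $\Gamma$ is not abelian. By Theorem \ref{thm.gen}, $\cK$
contains $S_5^+$, and then successively $S_6^+,\dots,S_n^+$.
\end{proof}

\begin{lemma}\label{lem.exp}
Put $\gamma_0=\kappa/\sqrt{12}$. Let $p\geq5$ be a prime and let $\sigma$ be a
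finite dimensional unitary representation of $\Gamma$ that factors through
$\PSL_2(\F_p)$ and has no non-zero invariant vectors. Then $\sigma(v)$ is
$(\gamma_0,(p-1)/4)$-expanding.
\end{lemma}

\begin{proof}
Write $A=\sigma(v)$. Take $C$ and $X$ as in \eqref{eq.exp}, with
$\dim K\leq(p-1)/4$ and $\|X\|_{\HS}=1$. Let $D$ be the left hand side of
\eqref{eq.exp}, and put $Y=(XX^*)^{1/2}$.

We first recall a standard inequality, compare \cite{AY}. For self-adjoint $Z$
and arbitrary $S$, we have $\|[S,|Z|]\|_{\HS}\leq\|[S,Z]\|_{\HS}$, as one sees
in an eigenbasis of $Z$. Taking
$Z=\bigl(\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\bigr)$ and
$S=A_{ij}\oplus C_{ij}$, we find
\[
\|[A_{ij},Y]\|_{\HS}^2\leq2\|A_{ij}X-XC_{ij}\|_{\HS}^2\;.
\]
Now $\sigma(a)$ and $\sigma(b)$ are combinations of two, respectively three,
entries of $A$, with coefficients of modulus one. Therefore
\[
\|[\sigma(a),Y]\|_{\HS}^2+\|[\sigma(b),Y]\|_{\HS}^2\leq6D\;.
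\]
Let $Y_0$ be the average of $Y$ under conjugation by $\sigma(\Gamma)$. Theorem
\ref{thm.selberg}, applied to $\sigma\ot\overline\sigma$, gives
$\kappa^2\|Y-Y_0\|_{\HS}^2\leq6D$.

Every eigenspace of the positive operator $Y_0$ is a subrepresentation of
$\sigma$, so it has dimension at least $(p-1)/2$. On the other hand, $Y$ has
rank at most $(p-1)/4$ and $\|Y\|_{\HS}=1$. Hence
\[
\|Y_0\|_{\HS}^2=\Tr(YY_0)\leq\Tr(Y)\,\|Y_0\|
\leq\Bigl(\frac{p-1}4\Bigr)^{1/2}\Bigl(\frac2{p-1}\Bigr)^{1/2}\|Y_0\|_{\HS}\;.
\]
So $\|Y_0\|_{\HS}^2\leq1/2$. It follows that $\|Y-Y_0\|_{\HS}^2\geq1/2$ and
$D\geq\kappa^2/12$.
\end{proof}

We now deform $\rho_p$. Consider the non-zero self-adjoint element
$c=\im[b_0,a_0]\in\C[\Gamma]$, whose $\ell^1$-norm is at most $2$. For
$s\in\R$, the freeness of $\langle a\rangle$ and $\langle b\rangle$ allows us
to define a representation $\rho_{p,s}$ of $\Gamma$ by
\[
\rho_{p,s}(a)=\rho_p(a)\quad\text{and}\quad
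\rho_{p,s}(b)=\rho_p(e^{\im sc}\,b\,e^{-\im sc})\;.
\]
We put $v_{p,s}=\rho_{p,s}(v)$. Then
\begin{equation}\label{eq.lip}
\|v_{p,s}-v_{p,s'}\|\leq4|s-s'|\;.
\end{equation}

\begin{proposition}\label{prop.family}
There exist $\gamma,s_0,\eta>0$ and $p_0\geq5$ such that the following hold for
all primes $p\geq p_0$.
\begin{enumerate}
\item If $|s|\leq s_0$, then $\Ad_0(v_{p,s})$ is $(\gamma,(p-1)/4)$-expanding.
\item We have $\mu(v_{p,s_0})-\mu(v_{p,0})>3\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\sigma$ be the conjugation representation of $\Gamma$ on
$L^2_0(\cL(H))$, where $H$ is the space of $\rho_p$. It has no invariant
vectors, because $\rho_p$ is irreducible. For $j,k\in\Z/3$, the map
$x\mapsto\sum_i\rho_p(b_{i-j})x\rho_p(b_{i-k})$ is the spectral projection
$\sigma(b_{k-j})$, and similarly for $a$. So $\Ad_0(v_{p,0})=\sigma(v)^t$,
which is $(\gamma_0,(p-1)/4)$-expanding by Lemma \ref{lem.exp}.

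By \eqref{eq.lip}, the entries of $\Ad_0(v_{p,s})$ differ from those of
$\Ad_0(v_{p,0})$ by at most $8n|s|$ in norm. The square root of the left hand
side of \eqref{eq.exp} thus changes by at most $8n^2|s|\,\|X\|_{\HS}$. This
proves the first statement, with $\gamma=\gamma_0/2$ and any
$s_0\leq\gamma_0/(16n^2)$.

Put $f_{ij}(s)=\tau_\Gamma(a_i\,e^{\im sc}b_je^{-\im sc})$. These six real
numbers have sum $1$, and $f_{ij}(0)=1/6$. In \eqref{eq.mu}, the only terms
that depend on $s$ are those that pair some $a_i$ with some $b_j$, and each
such pair occurs $12$ times. By \eqref{eq.trace},
\[
\lim_{p\to\infty}\bigl(\mu(v_{p,s})-\mu(v_{p,0})\bigr)
=\frac{12}{n^2}\sum_{i,j}\Bigl(f_{ij}(s)^2-\frac1{36}\Bigr)
=\frac{12}{n^2}\sum_{i,j}\Bigl(f_{ij}(s)-\frac16\Bigr)^2\;.
\]
We have $f_{00}'(0)=\tau_\Gamma(a_0\,\im[c,b_0])=\tau_\Gamma(c^2)>0$. So the
limit is strictly positive for all small $s>0$. Fix such an
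$s_0\leq\gamma_0/(16n^2)$, call the limit $4\eta$, and take $p_0$ large.
\end{proof}

\section{Rigidity of lacunary sequences}

We return to a sequence $(u^m)$ and its inclusion $N\subset M$.

\begin{definition}
The sequence $(u^m)$ is \emph{$\gamma$-lacunary} if $\Ad_0(u^m)$ is
$(\gamma,(\dim N_{m-1})^2)$-expanding for every $m\geq1$.
\end{definition}

\begin{notation}
We denote by $z_1,\dots,z_n\in M$ the minimal projections of level $0$. For
$x\in N$, we put
\[
\cA_{jk}\,x=n\,E_N(z_jxz_k)\;.
\]
We write $F_m=\cL(H_m)\ot1=N_{m-1}'\cap N_m$.
\end{notation}

Let $w^m=u^mu^{m-1}\cdots u^1\in M_n(N_m)$, which is a magic unitary. At level
$m$, we have $z_j=\sum_ie_i\ot w^m_{ij}$, and $E_N$ is given by $\tau\ot\id$.
So $\cA$ agrees with $\Ad(w^m)$ on $N_m$. It follows that $\cA$ extends to a
magic unitary on $L^2(N)$ whose entries commute with all the projections
$E_{N_m}$. With respect to $L^2(N_m)=L^2(\cL(H_m))\ot L^2(N_{m-1})$, we have
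\begin{equation}\label{eq.level}
\cA_{jk}=\sum_{r,l}\Ad(u^m)_{rl}\ot L(w^{m-1}_{rj})R(w^{m-1}_{lk})\;.
\end{equation}
Put $T=\frac1n\sum_j\cA_{jj}$. Since
$\sum_jw^{m-1}_{rj}w^{m-1}_{lj}=\delta_{rl}1$, formula \eqref{eq.level} gives
\begin{equation}\label{eq.T}
T(y\ot1)=T_{u^m}(y)\ot1\quad\text{for all }y\in\cL(H_m)\;.
\end{equation}
As $T$ is self-adjoint, it commutes with $E_{F_m}$.

\begin{proposition}\label{prop.gap}
If $(u^m)$ is $\gamma$-lacunary, then for every $m\geq0$ the restriction of
$\cA$ to $L^2(N)\ominus L^2(N_m)$ is $(\gamma,\dim N_m)$-expanding.
\end{proposition}

\begin{proof}
The space in question is the direct sum of the invariant subspaces
\[
\cH_i=L^2_0(\cL(H_i))\ot L^2(N_{i-1})\;,\qquad i>m\;.
\]
So it suffices to treat one $\cH_i$. Let $C$ be a magic unitary on $K$, where
$\dim K\leq\dim N_m\leq\dim N_{i-1}$. By \eqref{eq.level}, we have on
$\cH_i\ot\overline K$ that
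\[
\sum_{j,k}\cA_{jk}\ot\overline C_{jk}=\sum_{r,l}\Ad_0(u^i)_{rl}\ot C'_{rl}\;,
\quad\text{where }C'=L(w^{i-1})\,\overline C\,R(w^{i-1})^t\;.
\]
The three factors of $C'$ are magic unitaries with mutually commuting entries.
So $C'$ is a magic unitary on $L^2(N_{i-1})\ot\overline K$, a space of
dimension at most $(\dim N_{i-1})^2$. By \eqref{eq.form}, the required
inequality is an instance of the expansion property of $\Ad_0(u^i)$.
\end{proof}

\begin{remark}\label{rem.central}
For $x\in N$, we have $\cA_{jk}x-\delta_{jk}x=nE_N([z_j,x]z_k)$. Apply
Proposition \ref{prop.gap} with $m=0$, taking for $C$ the identity matrix on
$K=\C$. We obtain
\[
\gamma^2\|x-\tau(x)1\|_2^2\leq n^3\sum_j\|[z_j,x]\|_2^2\;.
\]
So every central sequence for $M$ that lies in $N$ is trivial.
\end{remark}

The next theorem is the main step. The point is that the bound does not depend
on $m$.

\begin{theorem}\label{thm.rigid}
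Let $(u^m)$ and $(\tilde u^m)$ be $\gamma$-lacunary sequences on the same
Hilbert spaces, with inclusions $N\subset M$ and $N\subset\tilde M$. Let
$\Psi:M\to\tilde M$ be a trace preserving isomorphism such that $\Psi(N)=N$ and
$\|\Psi(z_j)-\tilde z_j\|_2\leq\beta$ for all $j$. Then
\[
|\mu(u^m)-\mu(\tilde u^m)|\leq144\,n^4\beta^2\gamma^{-2}+4n\beta
\quad\text{for all }m\geq1\;.
\]
\end{theorem}

\begin{proof}
Let $V$ be the unitary on $L^2(N)$ induced by $\Psi$, and put
$\eps=2n^2\beta/\gamma$. Since $\Psi$ commutes with the expectations onto $N$,
we have
\begin{equation}\label{eq.almost}
\|(\tilde\cA_{jk}V-V\cA_{jk})x\|_2\leq2n\beta
\quad\text{for all }x\in N\text{ with }\|x\|\leq1\;.
\end{equation}

We first show that $\Psi$ almost preserves each $N_m$. Consider
\[
X=(1-E_{N_m})V|_{L^2(N_m)}:L^2(N_m)\to L^2(N)\ominus L^2(N_m)\;.
\]
The projection $E_{N_m}$ commutes with the entries of $\tilde\cA$, and
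$L^2(N_m)$ is invariant under those of $\cA$. By \eqref{eq.haar} and
\eqref{eq.almost},
\[
\sum_{j,k}\|\tilde\cA_{jk}X-X\cA_{jk}\|_{\HS}^2\leq4n^4\beta^2\dim N_m\;.
\]
Apply Proposition \ref{prop.gap} to $\tilde\cA$, with $C$ the restriction of
$\cA$ to $L^2(N_m)$. We get $\|X\|_{\HS}^2\leq\eps^2\dim N_m$, that is,
\[
\int_{\mathcal U(N_m)}\|\Psi(y)-E_{N_m}\Psi(y)\|_2^2\,dy\leq\eps^2\;.
\]
Let $x\in\mathcal U(N_m)$ and write $x=y\cdot y^*x$. The distance in
$\|\cdot\|_2$ from $\Psi(x)$ to the element
$E_{N_m}(\Psi(y))\,E_{N_m}(\Psi(y^*x))$ of $N_m$ is at most
\[
\|\Psi(y)-E_{N_m}\Psi(y)\|_2+\|\Psi(y^*x)-E_{N_m}\Psi(y^*x)\|_2\;.
\]
Integrating over $y$, we find
\begin{equation}\label{eq.near}
\|\Psi(x)-E_{N_m}\Psi(x)\|_2\leq2\eps
\quad\text{for all }m\geq0\text{ and }x\in\mathcal U(N_m)\;.
\end{equation}
The hypotheses are symmetric, so \eqref{eq.near} also holds for $\Psi^{-1}$.

Next, we show that $\Psi$ almost preserves each $F_m$. Take
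$x\in\mathcal U(F_m)$ and $y\in\mathcal U(N_{m-1})$. As $x$ commutes with
$N_{m-1}$, inequality \eqref{eq.near} for $\Psi^{-1}$ gives
\[
\|[\Psi(x),y]\|_2=\|[x,\Psi^{-1}(y)]\|_2\leq4\eps\;.
\]
Averaging over $y$ shows that $\Psi(x)$ is within $4\eps$ of its expectation
onto $N_{m-1}'\cap N$. Since $E_{F_m}=E_{N_m}E_{N_{m-1}'\cap N}$, we conclude
from \eqref{eq.near} that
\begin{equation}\label{eq.nearF}
\|\Psi(x)-E_{F_m}\Psi(x)\|_2\leq6\eps\quad\text{for all }x\in\mathcal U(F_m)\;.
\end{equation}

Finally, consider the contraction $W=E_{F_m}V|_{L^2(F_m)}$ on $L^2(F_m)$. Write
$S=T_{u^m}$ and $\tilde S=T_{\tilde u^m}$. By \eqref{eq.T}, these are the
restrictions of $T$ and $\tilde T$ to the reducing subspace $L^2(F_m)$. For an
operator $Z$ on $L^2(F_m)$, put $\|Z\|_{\tr}=\tr(Z^*Z)^{1/2}$. From
\eqref{eq.haar}, \eqref{eq.nearF} and \eqref{eq.almost}, we obtain
\[
\tr(1-W^*W)=\tr(1-WW^*)\leq36\eps^2\quad\text{and}\quad
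\|\tilde SW-WS\|_{\tr}\leq2n\beta\;.
\]
Because $S$ and $\tilde S$ are contractions, the first inequality gives
\[
0\leq\mu(u^m)-\|WS\|_{\tr}^2\leq36\eps^2\quad\text{and}\quad
0\leq\mu(\tilde u^m)-\|\tilde SW\|_{\tr}^2\leq36\eps^2\;.
\]
The second shows that $\|WS\|_{\tr}^2$ and $\|\tilde SW\|_{\tr}^2$ differ by at
most $4n\beta$. Hence $|\mu(u^m)-\mu(\tilde u^m)|\leq36\eps^2+4n\beta$, which
is the stated bound.
\end{proof}

\section{Hyperfinite subfactors with trivial standard invariant}

Take $\gamma$, $s_0$, $\eta$ and $p_0$ from Proposition \ref{prop.family}.
Choose primes $p_0\leq p_1<p_2<\cdots$ such that
\begin{equation}\label{eq.primes}
p_m\geq4(p_1\cdots p_{m-1})^4+1\quad\text{for all }m\geq1\;.
\end{equation}
Enumerate $S_n=\{g_1,\dots,g_{n!}\}$ and put $\nu=n!+1$. For
$t=(t_j)_{j\geq1}\in\R^\N$, define
\[
u^m_t=\begin{cases}
g_i\,v_{p_m,0}\,g_i^{-1}&\text{if }m\equiv i\bmod\nu\text{ with }1\leq i\leq n!\;,\\
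v_{p_m,\,s_0\sin t_j}&\text{if }m=j\nu\;.
\end{cases}
\]
The undeformed terms will control the standard invariant, while the deformed
ones carry the parameter. The Hilbert spaces do not depend on $t$. We denote
the resulting action and inclusion by $P_t$ and $N\subset M_t$.

\begin{theorem}\label{thm.main}
Let $n\geq5$ be an integer.
\begin{enumerate}
\item For every $t\in\R^\N$, the inclusion $N\subset M_t$ is an irreducible
hyperfinite subfactor of index $n$ with Temperley--Lieb--Jones standard
invariant. Every central sequence for $M_t$ that lies in $N$ is trivial.
\item Among these subfactors, there are continuum many isomorphism classes.
\item The relation on $\R^\N$ given by isomorphism of $N\subset M_t$ and
$N\subset M_{t'}$ has meager classes and is not classifiable by countable
structures.
\end{enumerate}
\end{theorem}

\begin{proof}
We have $\dim N_{m-1}=(p_1\cdots p_{m-1})^2$ and
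$\Ad_0(gug^{-1})=g\Ad_0(u)g^{-1}$ for $g\in S_n$. So, by \eqref{eq.primes} and
Proposition \ref{prop.family}, every sequence $(u^m_t)$ is $\gamma$-lacunary.

We check that it is mixing. Fix $l$ and let $Z$ be the $l$-th tensor power of
the representation $U$. The coefficients of these tensor powers span
$\cC(\cG)$. For a state $\varphi$ on $\cC(\cG)$, write $\varphi(Z)$ for the
contraction $(\id\ot\varphi)(Z)$ on $(\C^n)^{\ot l}$. Then $\Pi=h(Z)$ is the
projection onto the vectors fixed by $\cG$, and we have
\[
\varphi(Z)\Pi=\Pi\varphi(Z)=\Pi\quad\text{and}\quad
\varphi_{k,m}(Z)=\varphi_m(Z)\cdots\varphi_{k+1}(Z)\;.
\]
Let $\Pi_i$ be the projection onto the vectors fixed by $\cK_{g_i}$. By
\eqref{eq.trace}, $\varphi_{j\nu+i}(Z)\to\Pi_i$ as $j\to\infty$, for
$1\leq i\leq n!$. By Lemma \ref{lem.gen}, the ranges of the $\Pi_i$ intersect
in the range of $\Pi$. As the space is finite dimensional, it follows that
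$\|\Pi_{n!}\cdots\Pi_1(1-\Pi)\|<1$. Hence there is a $\lambda<1$ such that
\[
\|\varphi_{j\nu+n!}(Z)\cdots\varphi_{j\nu+1}(Z)(1-\Pi)\|\leq\lambda
\]
for all large $j$. Therefore $\varphi_{k,m}(Z)\to\Pi$ for every $k$. The first
statement now follows from Proposition \ref{prop.tlj} and Remark
\ref{rem.central}.

Choose $\beta>0$ with $144\,n^4\beta^2\gamma^{-2}+4n\beta\leq\eta$. Define
continuous functions $\mu_j:\R\to\R$ by
$\mu_j(x)=\mu(v_{p_{j\nu},\,s_0\sin x})$. By Proposition \ref{prop.family},
\begin{equation}\label{eq.sep}
\mu_j(\pi/2)-\mu_j(0)>3\eta\quad\text{for all }j\;.
\end{equation}
Call a set $\Omega\subset\R^\N$ \emph{small} if
$|\mu_j(t_j)-\mu_j(t'_j)|\leq\eta$ for all $t,t'\in\Omega$ and all $j$.

We claim that every isomorphism class is a countable union of small sets. Fix
$t^0$. For every $t$ in its class, choose an isomorphism
$\Psi_t:M_t\to M_{t^0}$ with $\Psi_t(N)=N$. It preserves the trace, since the
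algebras are factors. The space $L^2(M_{t^0})^n$ is separable, so it can be
partitioned into countably many sets of diameter at most $\beta$. Partition the
class of $t^0$ according to which of these sets contains
$(\Psi_t(z_1),\dots,\Psi_t(z_n))$. If $t$ and $t'$ lie in the same piece, then
Theorem \ref{thm.rigid} applies to $\Psi_{t'}^{-1}\Psi_t$. So every piece is
small, and the claim is proved.

By \eqref{eq.sep}, a small set contains at most one point of
$\{0,\pi/2\}^\N$. Every class therefore contains only countably many of these
points. This proves the second statement.

If $\Omega$ is small and $t'\in\Omega$, then
\[
\Omega\subset\prod_j\{x\in\R\mid|\mu_j(x)-\mu_j(t'_j)|\leq\eta\}\;.
\]
By \eqref{eq.sep}, each factor is a proper closed subset of $\R$. So the
product is closed and has empty interior, and all classes are meager. If
$t-t'\in\ell^1$, then $\sum_m\|u^m_t-u^m_{t'}\|<\infty$ by \eqref{eq.lip}. By
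Proposition \ref{prop.sum} and Lemma \ref{lem.cotensor}, the two subfactors are
then isomorphic. Theorem \ref{thm.hjorth} completes the proof.
\end{proof}

\begin{remark}
The factor $M_t$ is generated by $z_1,\dots,z_n$ and the matrix units of the
$N_m$. The trace of any word in these generators depends continuously on $t$.
So our family is Borel, and the class of all hyperfinite subfactors of index
$n$ with Temperley--Lieb--Jones standard invariant is not classifiable by
countable structures. By the first statement of the theorem, no $N\subset M_t$
is isomorphic to $N\otvn R\subset M_t\otvn R$, where $R$ is the hyperfinite
II$_1$ factor.
\end{remark}

\section{Applications to minimal actions of $\SO_q(3)$}

Let $0<q<1$ be determined by $q+q^{-1}=\sqrt n$. The coamenable quantum group
$\SO_q(3)$ is the quantum automorphism group of $M_2(\C)$, equipped with the
state whose density matrix has eigenvalues proportional to $q$ and $q^{-1}$
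\cite{So}. This state and the uniform state on $\C^n$ are both $\sqrt n$-forms.
By Section 4 of \cite{DV}, the quantum groups $\SO_q(3)$ and $\cG=S_n^+$ are
therefore monoidally equivalent. Let $(B,\omega)$ be the link algebra and put
\[
Q_t=B\boxtimes P_t\;.
\]

\begin{theorem}\label{thm.minimal}
For every $t\in\R^\N$, the algebra $Q_t$ is the Powers factor of type
{\rm III}$_{q^2}$. The action of $\SO_q(3)$ on $Q_t$ is minimal, and its fixed
point algebra is the hyperfinite {\rm II}$_1$ factor. These actions fall into
continuum many conjugacy classes, and their conjugacy is not classifiable by
countable structures.
\end{theorem}

\begin{proof}
By Theorem \ref{thm.dv}, the fixed point algebra is $N$ and all spectral
subspaces are non-zero. The algebra $N'\cap Q_t$ is globally invariant, so it
is generated by its spectral subspaces. These consist of $N$-central elements
of the spectral subspaces of $Q_t$. By Theorem \ref{thm.dv}, they correspond to
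$N$-central elements of the spectral subspaces of $P_t$. Since
$N'\cap P_t=\C1$, we get $N'\cap Q_t=\C1$. So the action is minimal and $Q_t$
is a factor.

A reduced ergodic action of a coamenable compact quantum group has a nuclear
underlying C$^*$-algebra \cite{DLRZ}. Hence $B$ is injective. As in the proof
of Lemma \ref{lem.cotensor}, $Q_t$ is the weak closure of the increasing union
of the algebras
\[
B\boxtimes(L^\infty(\cG)\ot N_m)\cong B\ot N_m\;.
\]
So $Q_t$ is injective.

We now determine the type. The modular group of $\omega$ acts on the spectral
subspaces of $B$ through the modular matrices of the irreducible
representations of the two quantum groups, see Section 4 of \cite{DV}. These
matrices are trivial for $\cG$. For the spin $k$ representation of $\SO_q(3)$,
the eigenvalues are $q^{2j}$ with $-k\leq j\leq k$. It follows that
$\sigma^\omega$ commutes with the action of $\cG$. So $\sigma^\omega\ot\id$
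restricts to the modular group of the state $\psi=(\omega\ot\tau)|_{Q_t}$. As
$Q_t$ contains a copy of $B$ at level $0$, the modular operator of $\psi$ has
spectrum $q^{2\Z}\cup\{0\}$. The centralizer of $\psi$ contains $N$ and is
therefore a factor. By \cite{Co1}, $Q_t$ is of type III$_{q^2}$, and by
\cite{Co2} it is the Powers factor.

By Theorem \ref{thm.dv}, the actions on $Q_t$ and $Q_{t'}$ are conjugate if and
only if those on $P_t$ and $P_{t'}$ are. This happens whenever
$t-t'\in\ell^1$, by Proposition \ref{prop.sum}. By Lemma \ref{lem.cotensor}, it
implies that $N\subset M_t$ and $N\subset M_{t'}$ are isomorphic. Theorem
\ref{thm.main} now shows that there are continuum many conjugacy classes and
that each of them is meager. We conclude with Theorem \ref{thm.hjorth}.
\end{proof}

\end{document}
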